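\documentclass[12pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\title[Injective surfaces for homology classes]{Injective surfaces for homology classes in rank one locally symmetric spaces}
\author{Claude}
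\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in a closed negatively curved locally symmetric manifold of dimension at least three, every rational second homology class, absolute or relative to a family of essential loops, has a multiple represented by a connected $\pi_1$-injective quasiconvex surface. This generalises a theorem of Liu and Markovi\'c about hyperbolic $3$-manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Every second homology class of a space is represented by a map from a closed surface, and every null-homologous loop bounds a map from a compact surface. It is much harder to make these maps $\pi_1$-injective. Thurston asked whether each class in a closed hyperbolic $3$-manifold has a multiple represented by a connected quasi-Fuchsian surface. Calegari asked whether each rationally null-homologous family of loops in a hyperbolic group virtually bounds an injective surface. Liu and Markovi\'c \cite{LM15} record both questions, and answer them for closed hyperbolic $3$-manifolds. We answer them in all higher dimensions, and for all the rank one geometries.

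\begin{theorem}\label{thm:intro}
Let $N$ be a closed real, complex, quaternionic or octonionic hyperbolic manifold of real dimension at least $3$.
\begin{enumerate}
\item Each class in $H_2(N;\Q)$ has a positive multiple represented by a connected closed oriented surface that is $\pi_1$-injective and quasiconvex.
\item Each rationally null-homologous finite family of oriented essential loops in $N$ has a finite cover that bounds a connected compact oriented surface that is $\pi_1$-injective and quasiconvex.
\end{enumerate}
\end{theorem}

Both parts are cases of Theorem~\ref{thm:main}, which prescribes the boundary and the relative homology class at the same time.

In dimension $3$, one can begin by representing a class by an embedded surface of least complexity, which is $\pi_1$-injective by the loop theorem. No such argument is available in higher codimension. We build the surface from a large supply of small triangles instead. The multiplicities of the triangles must solve a system of linear equations, and we find a solution with enough slack that its homology class can be moved in any direction.

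\subsection{Thurston's smearing}

The multiplicities come from the smearing construction in \cite[Ch.~6]{Thu79}. We illustrate it with a well-known observation, which will not be used later. See \cite{Bow04} for results in the same spirit.

\begin{proposition}\label{prop:smear}
Let $N$ be a closed real hyperbolic manifold, let $\Sigma$ be a closed oriented hyperbolic surface with a geodesic triangulation, and let $\epsilon>0$. There is a finite cover $F\to\Sigma$, branched over the vertices, and a map $F\to N$ that is within $\epsilon$ of a totally geodesic isometric immersion on each pair of adjacent triangles.
\end{proposition}

\begin{proof}[Sketch]
Put a frame at each vertex of $\Sigma$. Haar measure on the frame bundle of $N$ gives a measure on the totally geodesic copies of each triangle, and adjacent triangles induce the same measure on the copies of their common edge. Round the frames to a fine finite net. This leaves finitely many triangles, whose weights match along edges. The matching equations have integer coefficients, so they have a positive integer solution. Take that many copies of each triangle and glue.
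\end{proof}

\begin{remark}
The branch points destroy $\pi_1$-injectivity. We avoid them by using a triangulation whose vertices are closed curves, as in a spun ideal triangulation, since unwrapping a curve does no harm. The curves must then be sent to actual loops in $N$, and after this the smeared weights match only approximately. Most of our work goes into correcting the error while keeping the weights nonnegative.
\end{remark}

\subsection{Related results}

Kahn and Markovi\'c \cite{KM12} found quasi-Fuchsian surfaces in all closed hyperbolic $3$-manifolds. Hamenst\"adt \cite{Ham15} and Kahn and Rao \cite{KR25} found surface subgroups in the remaining cocompact rank one lattices, and Kahn, Labourie and Mozes \cite{KLM24} did so in many lattices of higher rank. These theorems do not prescribe a homology class.

The closest result to ours is \cite[Theorem~1.3]{LM15}, which gives Theorem~\ref{thm:intro} in dimension $3$. It rests on the good pants homology of \cite{KM15}, and has been developed further for $3$-manifolds in \cite{Sun22,LRS26}. All of these constructions use long pairs of pants, equidistributed by exponential mixing. Our pieces have bounded size, and we use no mixing. In particular, we do not assume any of the surface subgroup theorems above. We follow Bowen \cite{Bow09} in perturbing a fixed subgroup of the ambient Lie group until it lies virtually in the lattice, which he did for free groups. The plan of correcting a nearly balanced measure by a homological argument is that of \cite{KM15}.

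Beyond lattices, Calegari \cite{Cal08} represented second homology classes by injective surfaces in hyperbolic graphs of free groups with cyclic edge groups, and he settled the bounding question for surface groups in \cite{Cal09}. For random groups, see \cite{CW15}.

\subsection{Further directions}

We use the local homogeneity of $N$ to produce the first approximate solution, and we do not know what should replace it in variable curvature.

\begin{question}
Does Theorem~\ref{thm:intro} hold for every closed negatively curved manifold of dimension at least $3$?
\end{question}

Our equations are solved over $\Q$, so we have no control on the multiple.

\begin{question}
For $N$ as in Theorem~\ref{thm:intro}, is every class in $H_2(N;\Z)$ represented by a connected $\pi_1$-injective surface?
\end{question}

\subsection{Structure of the paper}

Section~\ref{sec:classical} fixes notation and lists the facts that we quote.

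Section~\ref{sec:main} contains the precise statement and its first reductions. There we build a model surface, show that it deforms freely, and approximate the frame bundle by a finite set.

Section~\ref{sec:weights} introduces ``labels'' and ``weights'', solves the matching equations, and assembles the surface. This finishes the proof unless $N$ is complex hyperbolic.

Section~\ref{sec:complex} treats that last case, in which the K\"ahler class forces us to mix two models.

\section{Classical results}\label{sec:classical}

\subsection{Frames and cocycles}

Let $\widetilde N$ be a rank one symmetric space of noncompact type and dimension at least $3$, scaled to have maximal sectional curvature $-1$. Let $G$ be the identity component of its isometry group, let $\g$ be the Lie algebra of $G$, and let $K$ be the stabiliser of a point $o$. There is a subgroup $J\cong \mathrm{PSL}_2(\R)$ of $G$ preserving a totally geodesic, totally real plane $\Pi\ni o$ of curvature $-1$. Let $h^s\in J$ be the unit speed transvections along a geodesic of $\Pi$ through $o$, and put $h=h^1$. Let $M$ be the centraliser of $\{h^s\}$ in $K$, and let $\g_0$ be its centraliser in $\g$. Every irreducible finite-dimensional representation of $\mathrm{PSL}_2(\R)$ has a zero weight, so $\Ad(J)\g_0$ spans $\g$.

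Let $\Lambda<G$ be a torsion-free cocompact lattice, and put $N=\Lambda\backslash\widetilde N$ and $X=\Lambda\backslash G$. A nontrivial element of $\Lambda$ with translation length $l$ is conjugate in $G$ to $h^lm$ for some $m\in M$. We give $X$ the metric induced by a left-invariant Riemannian metric on $G$. The right action of $G$ on $X$ preserves a probability measure $\mu$. Fix a neighbourhood $O$ of $1\in G$ on which $g\mapsto xg$ is injective for every $x\in X$.

\begin{definition}\label{def:cocycle}
A \emph{cocycle} on a combinatorial $2$-complex assigns an element $a(e)\in G$ to each oriented edge, so that $a(\bar e)=a(e)^{-1}$ and the product around each $2$-cell is $1$. Its \emph{holonomy} is the resulting homomorphism from the fundamental group to $G$.

Suppose that each vertex $u$ also carries a point $x(u)\in X$, and that $x(u)a(e)=x(u')$ for each edge $e$ from $u$ to $u'$. This determines a map from the complex to $N$. If $x(u)=\Lambda g$, then $e$ goes to the image of the geodesic from $go$ to $ga(e)o$, and each $2$-cell is filled by coning from a vertex. The induced homomorphism to $\Lambda$ is conjugate in $G$ to the holonomy.
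\end{definition}

\subsection{Homology}

Let $L\to N$ be a map from a finite disjoint union of circles. We write $H_2(N,L)$ for the relative homology of its mapping cylinder, so that $H_2(N)$ is the kernel of $\partial\colon H_2(N,L)\to H_1(L)$.

\begin{lemma}\label{lem:bundle}
The map $H_1(X;\R)\to H_1(N;\R)$ is an isomorphism. The map $H_2(X;\R)\to H_2(N;\R)$ is onto unless $N$ is complex hyperbolic, when its image is the kernel of the K\"ahler class.
\end{lemma}

\begin{proof}
The principal $K$-bundle $X\to N$ gives an exact sequence in real homology
\[H_2(X)\to H_2(N)\to H_1(K)\to H_1(X)\to H_1(N)\to0.\]
Outside the complex case $K$ is semisimple, so $H_1(K)=0$. In the complex case $H_1(K)=\R$, and the second arrow is the first Chern class, a nonzero multiple of the K\"ahler class.
\end{proof}

We also recall that the $G$-invariant $2$-forms on $\widetilde N$ are the multiples of the K\"ahler form in the complex case, and vanish otherwise.

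\subsection{Quasigeodesics and covers}

An \emph{$A$-quasigeodesic} has multiplicative and additive constants $A$. The next two statements are \cite[Ch.~3, Th\'eor\`eme~1.4]{CDP90} and \cite[Lemma~3.2]{Neu01}.

\begin{theorem}[Local to global]\label{thm:local}
For each $A$ there are $R$ and $A'$ such that a map from an interval to $\widetilde N$ is an $A'$-quasigeodesic whenever its restrictions to subintervals of length at most $R$ are $A$-quasigeodesics.
\end{theorem}

\begin{lemma}[Prescribing boundary degrees]\label{lem:neumann}
Let $F$ be a connected compact orientable surface with positive genus and nonempty boundary, and choose a partition of $D\geq1$ for each boundary circle. If the total number of parts has the parity of $D\chi(F)$, then some connected $D$-fold cover of $F$ has these partitions as its boundary degrees.
\end{lemma}

\section{Representability of relative homology classes}\label{sec:main}

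\begin{theorem}\label{thm:main}
Let $N$ be a closed negatively curved locally symmetric manifold of dimension at least $3$. Let $L\to N$ be a finite, possibly empty, family of essential loops, and let $\alpha\in H_2(N,L;\Q)$. There are a connected compact oriented surface $F$ with $\chi(F)<0$ and a map $(F,\partial F)\to(N,L)$ representing a positive multiple of $\alpha$, such that $\pi_1F\to\pi_1N$ is injective with quasiconvex image. Each circle of $\partial F$ covers a circle of $L$, and the circles over a given one all have degrees of the same sign.
\end{theorem}

\begin{proof}
{\bf Plan of the proof.} We begin with three reductions.
\begin{enumerate}
\item We may replace $N$ by a finite cover, $L$ by its pullback, and $\alpha$ by its transfer. So we assume that $N=\Lambda\backslash\widetilde N$ as in Section~\ref{sec:classical}.
\item We orient the loops $\gamma_j$ of $L$ so that $\partial\alpha=\sum_jn_j[\gamma_j]$ with all $n_j\geq0$.
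\item The class $\alpha$ comes from a class relative to those loops with $n_j>0$. So we discard the others.
\end{enumerate}
The theorem is now Theorem~\ref{thm:real} when $N$ is not complex hyperbolic, and is proved in Section~\ref{sec:complex} when it is.
\end{proof}

\subsection{The model surface}

\begin{construction}[Cell structure]\label{cnst:cells}
Let $d=\dim\g_0$. Let $S$ be a closed oriented surface containing disjoint subsurfaces $P_1,P_2,Q$. Here each $P_i$ has genus $d+1$ and connected boundary, and $Q$ is a two-holed torus with connected complement. We need $Q$ only in Section~\ref{sec:complex}. Choose a simplicial triangulation of $S$ with an even number of vertices, none in $P_1\cup P_2\cup Q$, such that no triangle meets both $P_1$ and $P_2$. This is arranged by taking a fine triangulation and shrinking the subsurfaces to thin neighbourhoods of spines in general position.

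At each vertex $v$ choose one corner, and remove from it the interior of a small monogon with vertex $v$. This leaves a compact surface $\Sigma_0$ with one boundary circle $c_v$ for each $v$, which we give the boundary orientation. Group the vertices in pairs $\{v,v'\}$, and call one member of each pair \emph{positive}. Glue $c_v$ to the reverse of $c_{v'}$, matching $v$ with $v'$, to obtain a closed oriented surface $\Sigma$.

The edges of $\Sigma$ are the \emph{loops} $c_v$ and the original edges, which we call \emph{arcs}. Fix an orientation of each arc. The $2$-cells are called \emph{polygons}. Each polygon has three arcs in its boundary, its \emph{sides}, and may have a loop between two consecutive sides.
\end{construction}

Give $\Sigma$ a hyperbolic metric in which each loop is a closed geodesic of length $1$. Develop $\widetilde\Sigma$ onto $\Pi$. At each vertex take the unit vector along $c_v$, with $v$ positive. Since $J$ acts simply transitively on the unit vectors of $\Pi$, this assigns an element $g(u)\in J$ to each vertex $u$ of $\widetilde\Sigma$. The formula $a_0(e)=g(u)^{-1}g(u')$, for an edge from $u$ to $u'$, defines a cocycle on $\Sigma$. It satisfies $a_0(c_v)=h$ for positive $v$.

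\begin{lemma}\label{lem:stable}
There is a neighbourhood $U$ of $1\in G$ with the following property. Let $F$ be a connected surface obtained from a finite cover of $\Sigma_0$ by gluing some pairs of boundary circles over $\Sigma$. Let $a'$ be a cocycle on $F$ with $a'(e)\in a_0(e)U$ for every edge. Then the holonomy of $a'$ is injective, and its orbit map to $\widetilde N$ is a quasi-isometric embedding.
\end{lemma}

Here, and below, a circle over $c_v$ is only ever glued to a circle over $c_{v'}$.

\begin{proof}
The surface $F$ immerses in $\Sigma$ with geodesic boundary, so $\widetilde F$ is a convex subcomplex of $\widetilde\Sigma$. Multiplying along edge paths and applying the result to $o$, the cocycles $a_0$ and $a'$ define maps $\varphi$ and $\varphi'$ from the vertices of $\widetilde F$ to $\widetilde N$. The map $\varphi$ is isometric.

Vertices at distance at most $R$ are joined by an edge path in $\widetilde F$ whose length is bounded in terms of $R$ and $\Sigma$ alone. So for each $R$, if $U$ is small enough, the distances between their images under $\varphi$ and under $\varphi'$ differ by at most $1$. Approximate a geodesic of $\widetilde F$ by nearby vertices. Its image under $\varphi'$ is then a local $A$-quasigeodesic, where $A$ depends only on $\Sigma$ and the scale is as large as we like. By Theorem~\ref{thm:local}, $\varphi'$ is a quasi-isometric embedding. The holonomy thus has finite kernel, and $\pi_1F$ is torsion-free.
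\end{proof}

\subsection{Deforming the model}

We first remove the infinitesimal symmetries of $a_0$ by bending, as in \cite{JM87}. See \cite{KP14} for general results of this kind.

\begin{construction}[Bending]\label{cnst:bend}
Let $\rho\colon\pi_1P_i\to J$ be the holonomy, and let $u_0,u_0',\dots,u_d,u_d'$ be standard generators. Write $\rho(u_j)=g_jh^{l_j}g_j^{-1}$ with $g_j\in J$, and let $W_1,\dots,W_d$ be a basis of $\g_0$. For $1\leq j\leq d$ and small $\epsilon>0$, replace $\rho(u_j')$ by $\rho(u_j')g_j\exp(\epsilon W_j)g_j^{-1}$. The commutators $[\rho(u_j),\rho(u'_j)]$ do not change, so this deforms the flat $G$-bundle inside $P_i$ only. Doing so for $i=1,2$ gives a cocycle $a$ on $\Sigma$ that equals $a_0$ on the loops. We take $\epsilon$ so small that each $a(e)$ lies in the interior of $a_0(e)U$.

\emph{The new holonomy of $P_i$ fixes no nonzero vector of $\g$.} Indeed, a fixed vector is fixed by $\rho(u_0)$ and $\rho(u_0')$, and hence by $J$, by Zariski density. It is therefore fixed by each $\exp(\epsilon W_j)$. As $\epsilon$ is small, it lies in the kernel of each $\ad W_j$. So it commutes with $\Ad(J)\g_0$, which spans $\g$, and it is zero.
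\end{construction}

For a family $\xi=(\xi_e)$ of vectors in $\g$, indexed by the arcs, put $a_\xi(e)=a(e)\exp\xi_e$ and $a_\xi(c_v)=a(c_v)$. Let $\mathcal V$ be the set of $\xi$ for which $a_\xi$ is a cocycle. The next lemma is a relative form of the usual smoothness criterion \cite{Gol84}.

\begin{lemma}\label{lem:submersion}
Near $0$ the set $\mathcal V$ is a manifold. For any two sides $e,e'$ of a polygon, the map $\mathcal V\to\g\times\g$ given by $\xi\mapsto(\xi_e,\xi_{e'})$ is a submersion at $0$.
\end{lemma}

\begin{proof}
Let $D_t$ be the derivative at $0$ of the product around the polygon $t$. It is a sum of three terms $\pm\Ad(g)\xi_e$, one for each side. Fix $t$. It suffices to solve the equations $D_{t'}\xi=y_{t'}$, for all polygons $t'$, with arbitrary right-hand sides and with $\xi$ prescribed on two sides of $t$.

The equation for $t$ determines $\xi$ on the third side. We claim that the other equations are linearly independent in the remaining unknowns. A linear relation among them is a family of covectors, one for each $t'\neq t$, which correspond under parallel transport across each arc that is not a side of $t$. These open polygons and arcs form a connected surface containing $P_1$ or $P_2$. Since $\g^*\cong\g$, Construction~\ref{cnst:bend} shows that the covectors vanish.
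\end{proof}

\begin{lemma}[Contraction]\label{lem:contract}
There are $\lambda<1$, $\sigma_0>0$, and a norm $|\cdot|_e$ on $\g$ for each arc $e$, with the following property. If $e$ is a side of $t$ and $|\eta|_e\leq\sigma_0$, then some $\xi\in\mathcal V$ has $\xi_e=\eta$ and $|\xi_{e'}|_{e'}\leq\lambda|\eta|_e$ for both other sides $e'$ of $t$.
\end{lemma}

\begin{proof}
Fix a Euclidean norm on $V=T_0\mathcal V$. Let $V_e=\{z\in V: z_e=0\}$, and let $|\eta|_e$ be the least norm of a vector $z\in V$ with $z_e=\eta$. The minimiser $z$ is orthogonal to $V_e$. We have $|z_{e'}|_{e'}\leq|z|=|\eta|_e$, with equality only if $z$ is also orthogonal to $V_{e'}$. But $V_e+V_{e'}=V$ by Lemma~\ref{lem:submersion}, so the inequality is strict when $\eta\neq0$. By compactness, it holds with a uniform factor less than $1$. Finally, by the implicit function theorem, there is $\xi\in\mathcal V$ with $\xi_e=\eta$ and $\xi=z+O(|\eta|_e^2)$.
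\end{proof}

\begin{notation}\label{not:sigma}
Fix $0<\sigma\leq\sigma_0$ so small that the following hold when $|\xi_e|_e\leq\sigma$ for all $e$. The element $\exp\xi_e$ lies in $O$ and determines $\xi_e$. The element $a_\xi(e)$ lies in $a_0(e)U$, for either orientation of $e$. The product of $a_\xi$ around each polygon lies in the interior of $O$.

Fix a probability measure $\nu$ on $\mathcal V$ with a smooth, compactly supported density that is positive at $0$. We take its support so small that $|\xi_e|_e\leq\sigma/2$ there, and that the maps of Lemma~\ref{lem:submersion} are submersions there.

From now on, only a parameter $\delta>0$ varies, and it is always assumed small. The symbols $O(\delta)$ and $o(1)$ refer to $\delta\to0$, and functions are measured in the supremum norm.
\end{notation}

\subsection{The finite approximation}

We replace the map $x\mapsto xh$ by a permutation, following Lax \cite{Lax71}, and we plant the loops of $L$ among its cycles.

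\begin{lemma}\label{lem:finite}
There are a finite set $\Omega$ of points of $X$, with repetitions allowed, a permutation $T$ of $\Omega$, and an integer $k\geq1$ such that:
\begin{enumerate}
\item $X$ has a Borel partition $\{B_x\}_{x\in\Omega}$, where $\mu(B_x)=1/|\Omega|$ and $B_x$ lies within $\delta$ of $x$,
\item $Tx=xh_x$, where $h_x\in G$ is within $O(\delta)$ of $h$,
\item $T$ has pairwise distinct cycles $C_j^+$ and $C_j^-$ with $|C_j^+|=|C_j^-|$, such that the loop in $N$ determined by $C_j^\pm$ and the elements $h_x$ is freely homotopic to $\gamma_j^{\pm k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Partition $X$ into sets of equal measure and diameter less than $\delta$, and let $\Omega_0$ contain a point of each. The matrix $|\Omega_0|\,\mu(B_xh\cap B_y)$ is doubly stochastic. So there is a permutation $T_0$ with $B_xh\cap B_{T_0x}\neq\emptyset$ for all $x$. If $L$ is empty we are done, with $k=1$.

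Otherwise, represent each $\gamma_j^{\pm1}$ by an element $gh^{l_j}mg^{-1}$ of $\Lambda$, where $g\in G$ and $m\in M$ depend on $j$ and on the sign. Since $M\times\R/\Z$ is compact, there is a $k$ such that every $m^k$ is within $\delta$ of $1$ and every $kl_j$ is within $\delta$ of a positive integer $\ell_j$. For $0\leq i<\ell_j$, choose $x_i\in\Omega_0$ within $\delta$ of $\Lambda gh^i$. Then $x_{i+1}$ is within $O(\delta)$ of $x_ih$ for all $i\in\Z/\ell_j$, and the resulting loop is homotopic to $\gamma_j^{\pm k}$.

Let $\tau_i$ be the permutation of $\Omega_0$ exchanging $T_0x_i$ with $x_{i+1}$. It moves points by $O(\delta)$. The permutation $(x,i)\mapsto(\tau_iT_0x,i+1)$ of $\Omega_0\times\Z/\ell_j$ has the points $(x_i,i)$ as a cycle. Let $\Omega$ be the disjoint union of these sets over all $j$ and both signs, and divide each $B_x$ equally among the copies of $x$.
\end{proof}

We write $T_v=T$ when $v$ is positive, and $T_v=T^{-1}$ otherwise.

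\section{Labels, weights, and gluing}\label{sec:weights}

\subsection{The complex of labels}

\begin{definition}[Labels]
A \emph{label} of an arc $e$ is a pair $(x,y)\in\Omega^2$, placed at its endpoints, with $y=xa(e)\exp\eta$ and $|\eta|_e\leq\sigma$. The number $|\eta|_e$ is its \emph{size}. A label of the loop $c_v$ is a pair $(x,T_vx)$. A label of a polygon assigns elements of $\Omega$ to the vertices of its boundary path so that each edge receives a label. It is determined by the triple $(x_0,x_1,x_2)$ found at the initial vertices of the three sides, read along the boundary path.

Let $Y$ be the finite $2$-complex whose cells are the labelled cells of $\Sigma$. Its edges carry the elements $a(e)\exp\eta$ and $h_x$. Their product around a labelled polygon lies in $O$ and fixes $x_0$, so it is $1$. Thus they form a cocycle, and Definition~\ref{def:cocycle} gives a map $Y\to N$.
\end{definition}

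Let $b_i$ be the product of $a$ along the boundary of a polygon from the vertex carrying $x_0$ to the vertex carrying $x_i$. The \emph{position} of $x_i$ is $x_ib_i^{-1}\in X$. The sides of a labelled polygon have small size when the three positions are close together.

\begin{definition}[Weights]
A \emph{weight} $w$ consists of a real function $w_t$ on $\Omega^3$, supported on labels, for each polygon $t$. We regard it as the $2$-chain in $Y$ with coefficients $w_t/|\Omega|^3$. \emph{Marginals} are taken by averaging over the omitted coordinates. Two of the three coordinates determine, and are determined by, the pair at the endpoints of a side $e$. We write $w^{t,e}$ for the corresponding marginal, as a function of this pair.

A weight is \emph{balanced} if $w^{t,e}=w^{t',e}$ whenever $t$ and $t'$ share the arc $e$. Equivalently, $\partial w$ is supported on labelled loops. It is \emph{connected} if any two labelled polygons in its support are joined by a sequence in its support in which consecutive terms share a labelled arc.
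\end{definition}

Fix a positive vertex $v_0$. Regard $C_j^\pm$ as circles in $Y$ lying over $c_{v_0}$, and put $b=\sum_jn_j(C_j^+-C_j^-)$. Fix homotopies from these circles to $\gamma_j^{\pm k}$. A weight $w$ with
\begin{equation}\label{eq:boundary}
\partial w=\theta\,b/|\Omega|
\end{equation}
then has a class $[w]\in H_2(N,L;\R)$. Its boundary is $\theta'\partial\alpha$, where $\theta'=2k\theta/|\Omega|$. So $[w]-\theta'\alpha$ lies in $H_2(N;\R)$.

The pairing of $[w]-\theta'\alpha$ with a closed $2$-form $\omega$ differs from $\int_w\omega$ by $\theta$ times a number that does not depend on $w$ or $\theta$. We choose a rational $\theta>0$, depending on $\delta$, so small that this difference is $o(1)$ for a fixed family of forms spanning $H^2(N;\R)$. We also require $\theta=o(1)$.

\begin{construction}[The smeared weight]\label{cnst:smear}
Let $t$ be a polygon. Choose $z_0\in X$ and $\xi\in\mathcal V$ independently, with laws $\mu$ and $\nu$. Put $z_0$ at the first vertex of $t$ and carry it around the boundary using $a_\xi$. Let $(z_0,z_1,z_2)$ be the points at the initial vertices of the sides. By Lemma~\ref{lem:submersion}, this triple has a continuous density $\Phi_t$ with respect to $\mu^3$. Let $p_t(x_0,x_1,x_2)$ be the average of $\Phi_t$ over $B_{x_0}\times B_{x_1}\times B_{x_2}$. Since $|\xi_e|_e\leq\sigma/2$, this is supported on labels, and defines a weight $p\geq0$.
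\end{construction}

\begin{lemma}\label{lem:smear}
The weight $p$ has the following properties.
\begin{enumerate}
\item Its marginal on each single coordinate is $1$.
\item $p^{t,e}-p^{t',e}=o(1)$ whenever $t$ and $t'$ share $e$.
\item There are $r,\varpi>0$, independent of $\delta$, such that $p_t\geq\varpi$ on all triples whose positions have diameter less than $r$.
\item There is $\kappa\in H_2(N;\R)$, independent of $\delta$, with $\int_p\omega=\langle\omega,\kappa\rangle+o(1)$ for each closed $2$-form $\omega$. It is zero if $N$ is not complex hyperbolic.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $z_i$ has law $\mu$, which gives (1). The points at the two ends of $e$ have the law of $(z,za_\xi(e))$, whichever polygon is used. This law has a continuous density $\Psi_e$ on $X^2$. The number $p^{t,e}(x,y)$ is an average of $\Psi_e$ over a set within $O(\delta)$ of $(x,y)$, so (2) follows from uniform continuity. The density $\Phi_t$ is positive on the compact set of triples with equal positions, which gives (3).

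For (4), lift $\omega$ to $\widetilde N$, and let $\bar\omega$ be the average of $g^*\omega$ over $\Lambda g\in X$. This form is $G$-invariant. Let $\Delta_t(\xi)$ be the coned disc in $\widetilde N$, based at $o$, that $a_\xi$ determines on $t$. The integral of a form over such a disc depends continuously on its vertices. Hence
\begin{equation}\label{eq:kappa}
\int_p\omega\ \longrightarrow\ \int_{\mathcal V}\Big(\sum_t\int_{\Delta_t(\xi)}\bar\omega\Big)\,d\nu(\xi).
\end{equation}
Outside the complex case $\bar\omega=0$. In the complex case $\bar\omega$ is the $L^2$-projection of $\omega$ onto the line spanned by the K\"ahler form. As that form is harmonic, $\bar\omega$ depends only on the class of $\omega$.
\end{proof}

We take $r$ less than the convexity radius of $X$, and call the triples in (3) \emph{central}. On central triples we can afford small corrections of either sign.

\subsection{A filling lemma}

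Let $A_0,A_1,A_2$ be finite sets with maps to $X$. In the application each $A_i$ is $\Omega$, mapped by position. The \emph{width} of a function on a product of these sets is the largest diameter in $X$ of a tuple in its support.

A \emph{cycle} is a triple of functions $f_i$ on $A_i\times A_{i+1}$, for $i\in\Z/3$, of width less than $r$, such that $f_{i-1}$ and $f_i$ have the same marginal on $A_i$. It determines a real $1$-cycle in $X$, made of short geodesics with coefficients $f_i/(|A_i||A_{i+1}|)$. A function $w$ on $A_0\times A_1\times A_2$ of width less than $r$ likewise determines a $2$-chain of small triangles. Its boundary is the cycle $\partial w$ formed by the three marginals of $w$.

The point of the next lemma is that its constant does not depend on the sizes of the $A_i$.

\begin{lemma}\label{lem:fill}
Let $0<s\leq r/1000$ and $\vartheta>0$. Fix a finite partition of $X$ into \emph{blocks} of diameter less than $s$, and fix norms on $H_*(X;\R)$. There is a constant $C$ such that the following hold whenever each block contains at least $\vartheta|A_i|$ points of each $A_i$.
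\begin{enumerate}
\item Functions $m_0$ on $A_0$ and $m_1$ on $A_1$ with equal means are the marginals of a function $f$ of width at most $2s$, with $\|f\|\leq C\max\|m_i\|$.
\item Each $\zeta\in H_1(X;\R)$ is the class of a cycle $(f,0,0)$ of width at most $2s$, with $\|f\|\leq C|\zeta|$.
\item Each cycle $(f_0,f_1,f_2)$ of width at most $r/100$ that is null-homologous in $X$ equals $\partial w$, where $w$ has width less than $r$ and $\|w\|\leq C\max\|f_i\|$.
\item Each $\beta\in H_2(X;\R)$ is the class of some $w$ of width less than $r$, with $\partial w=0$ and $\|w\|\leq C|\beta|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a function \emph{coarse} if it depends only on the blocks of its arguments. Recording the total coefficient of each product of blocks identifies coarse functions with chains in a fixed finite complex, whose vertices are blocks coloured $0$, $1$ or $2$. This changes norms by a factor bounded in terms of $\vartheta$. Homology classes can be computed by moving each point to a base point of its block. So for coarse data it is enough to find a solution in this fixed complex, as linear algebra then supplies the bound.

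For a point $x$, let $u_x$ denote the function of mean $1$ on $A_i$ that is constant on the block of $x$ and zero elsewhere. It is bounded by $1/\vartheta$.

(1) Let $\bar m_i$ be the block average of $m_i$. The function $(m_0-\bar m_0)(x)u_x(y)$ has marginals $m_0-\bar m_0$ and $0$. Treating $m_1$ in the same way reduces us to coarse data. Now use the bipartite graph joining a block of colour $0$ to a block of colour $1$ when their closures meet. It is connected, because $X$ is.

(2) Every loop in $X$ is homotopic to a closed path in this graph.

(4) An integral class is represented by a map from a closed oriented surface. Triangulate the surface finely, subdivide barycentrically, and colour each barycentre by the dimension of its simplex. Replacing each vertex by its block gives the required coarse chain.

(3) Let $m$ be the common marginal of $f_0$ and $f_2$ on $A_0$, and put
\[w(x,y,z)=f_0(x,y)u_x(z)+u_x(y)f_2(z,x)-m(x)u_x(y)u_x(z).\]
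Two of its marginals are $f_0$ and $f_2$. Subtracting $\partial w$ therefore leaves a cycle $(0,f',0)$, and $f'$ has zero marginals. Next subtract the boundary of $f'(y,z)u_y(x)$. This leaves $(0,0,f'')$, where $f''(z,x)$ depends on $x$ only through its block. Finally subtract the boundary of $f''(z,x)u_z(y)$. This leaves $(f''',0,0)$ with $f'''$ coarse. Each step multiplies norms by a bounded factor and adds at most $s$ to the width.

It remains to fill null-homologous coarse cycles of width at most $r/50$ in colours $0$ and $1$. They are spanned by unions of closed alternating paths that bound a map from a compact oriented surface. Triangulate this surface so that each boundary edge is a path of two steps between vertices of colour $0$, and each triangle has image of diameter less than $r/2$. Then subdivide and colour as in (4).
\end{proof}

We always use blocks with nonempty interior. By Lemma~\ref{lem:finite}(1), the hypothesis then holds for $A_i=\Omega$, with $\vartheta$ independent of $\delta$.

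\subsection{Balancing the weights}

Near the edge of its support $p$ is too small to absorb negative corrections. We first drive the error inwards, using positive corrections only.

\begin{lemma}\label{lem:push}
Fix $0<\sigma_*<\sigma$. There is a weight $p'\geq p$ with $p'-p=o(1)$, such that:
\begin{enumerate}
\item $p'$ satisfies the balance equation at every arc label of size greater than $\sigma_*$,
\item every labelled arc is joined to one of size at most $\sigma_*$ by a sequence of labelled polygons in the support of $p'$, with consecutive terms sharing a labelled arc.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\lambda<\lambda'<1$. Suppose that we have a weight whose imbalance is at most $\varepsilon$, where $0<\varepsilon=o(1)$, and is confined to labels of size at most $\sigma'$, where $\sigma_*<\sigma'\leq\sigma$. Initially this holds for $p$ with $\sigma'=\sigma$.

Consider a label of size at most $\sigma'$ on an arc $e$. Choose a number $n_t\in[\varepsilon,2\varepsilon]$ for each of the two polygons $t$ containing $e$, so that adding these numbers to the two marginals balances the label. The label fixes two coordinates of a triple for $t$. The cocycle supplied by Lemma~\ref{lem:contract} gives a point $z\in X$ for the third. Let $\Omega'$ be the set of points of $\Omega$ within $\epsilon'$ of $z$. Any choice of the third coordinate in $\Omega'$ gives the other two sides size at most $\lambda\sigma'+O(\epsilon'+\delta)$. We fix $\epsilon'$, independently of $\delta$, so that this is at most $\lambda'\sigma'$. Add $n_t|\Omega|/|\Omega'|$ to the weight of each of these triples.

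Do this for all such labels at once. Since $|\Omega|/|\Omega'|$ is bounded, and a triple receives at most three contributions, the weight changes by $O(\varepsilon)$. The old imbalance is cancelled. The new one is $O(\varepsilon)$ and is confined to labels of size at most $\lambda'\sigma'$. After a number of rounds independent of $\delta$ we obtain (1). We also obtain (2), because every $n_t$ was positive.
\end{proof}

\begin{proposition}\label{prop:balance}
There is a nonnegative connected weight $w=p+o(1)$ satisfying \eqref{eq:boundary}. In particular $w$ is balanced, and $[w]-\theta'\alpha=\kappa+o(1)$.
\end{proposition}

\begin{proof}
Choose $\sigma_*$ so that a side of size at most $\sigma_*$ has its two positions within $r/100$, in either polygon. Choose $s\leq r/1000$ so that two coordinates with positions within $2s$ give a label of size at most $\sigma_*$. Let $p'$ be given by Lemma~\ref{lem:push}. We prescribe the marginals at the vertices, then those on the arcs, and then fill the polygons.

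\emph{Vertices.} Let $\psi^\pm$ be the function on $\Omega$ equal to $n_j$ on $C_j^\pm$ and to $0$ elsewhere. These two functions have the same mean $\bar\psi$. Put
\[m_{v_0}=1+\theta(\psi^+-\bar\psi),\qquad m_{v_0'}=1+\theta(\psi^--\bar\psi),\]
and $m_v=1$ for all other $v$. Each $m_v$ is $T$-invariant, has mean $1$, and equals $1+o(1)$.

\emph{Arcs.} For each arc $e$, choose a polygon $t$ containing it. By Lemma~\ref{lem:fill}(1), we can change $p'^{\,t,e}$ to a function $q_e$ whose marginal at each endpoint $v$ is $m_v$. For both polygons $t$ containing $e$, we then have:
\begin{equation}\label{eq:small}
q_e-p'^{\,t,e}\text{ is }o(1)\text{ and is supported on labels of size at most }\sigma_*.
\end{equation}
Let $\zeta_t$ be the $1$-chain of $Y$, lying over the boundary path of $t$, with coefficients $q_e/|\Omega|^2$ on the sides and $m_v/|\Omega|$ on the loops. It is a cycle, since the marginals match and are $T$-invariant. The arcs cancel in pairs, so
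\[\sum_t\zeta_t=\theta\,b/|\Omega|.\]
This sum is null-homologous in $N$, as $\partial\alpha$ is. Moreover $\zeta_t-\partial p'_t$ has total mass $o(1)$, and edges have bounded length in $N$. So each class $[\zeta_t]\in H_1(N;\R)$ is $o(1)$.

A cycle in the sense of Lemma~\ref{lem:fill}, supported on labels of the sides of $t$, also gives a cycle in $Y$, in which each loop of $t$ is weighted by the common marginal at its corner. The cycles in $X$ and in $Y$ have the same class in $H_1(N;\R)$. To see this, join the image of each $x_i$ in $N$ to the image of its position, along the geodesic determined by $b_i^{-1}$. Corresponding paths are then homotopic along these connecting geodesics, and the connecting geodesics cancel. We identify $H_1(X;\R)$ with $H_1(N;\R)$ by Lemma~\ref{lem:bundle}.

By Lemma~\ref{lem:fill}(2), we may add to $q_e$ a function with zero marginals and any prescribed class of size $o(1)$, without disturbing \eqref{eq:small}. This transfers that class between the two polygons containing $e$. Work inwards from the leaves of a spanning tree in the dual graph of the triangulation. Since $\sum_t[\zeta_t]=0$, we arrive at $[\zeta_t]=0$ for every $t$.

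\emph{Polygons.} For each $t$, the three functions $q_e-p'^{\,t,e}$ now form a cycle in the sense of Lemma~\ref{lem:fill}. It has width at most $r/100$ and norm $o(1)$, and its class is $[\zeta_t-\partial p'_t]=0$. Fill it by Lemma~\ref{lem:fill}(3), and add the filling to $p'_t$. The resulting weight has $\partial w_t=\zeta_t$, and so satisfies \eqref{eq:boundary}. The filling is $o(1)$ and is supported on central triples, where $p'\geq\varpi$. So $w\geq0$, and $w$ has the same support as $p'$. The estimate for $[w]$ follows from Lemma~\ref{lem:smear}(4) and the choice of $\theta$.

Finally we check that $w$ is connected. In each of the two adjacent polygons, a label of size at most $\sigma_*$ extends to a triple whose positions have diameter less than $r/2$. Any two such triples for the same polygon are joined through central triples by changing one coordinate at a time, because $X$ is connected and the positions are $O(\delta)$-dense. Each such change preserves one labelled side. Every arc has labels of size at most $\sigma_*$, so these triples are all joined to one another, across all polygons. Lemma~\ref{lem:push}(2) joins the rest of the support to them.
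\end{proof}

\begin{corollary}\label{cor:move}
Let $\beta=o(1)$ lie in the image of $H_2(X;\R)\to H_2(N;\R)$. There is a nonnegative weight with the same support and boundary as $w$, and with class $[w]+\beta$.
\end{corollary}

\begin{proof}
Lift $\beta$ to a class of size $o(1)$ in $H_2(X;\R)$, apply Lemma~\ref{lem:fill}(4) in one polygon, and add the result to $w$. It is $o(1)$ and is supported on central triples. Its marginals vanish, so it is a $2$-cycle in $Y$. Moving the vertices along the connecting geodesics used above shows that its class in the aspherical manifold $N$ is $\beta$.
\end{proof}

\subsection{Assembling the surface}

\begin{proposition}\label{prop:glue}
Let $w$ be a nonzero, nonnegative, connected, rational weight satisfying \eqref{eq:boundary}. A positive multiple of $[w]$ is represented by a surface with the properties in Theorem~\ref{thm:main}.
\end{proposition}

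\begin{proof}
Clear denominators, and take the indicated number of copies of each labelled polygon. As $w$ is balanced, we can glue their sides in pairs, matching labels. The link of a vertex in $\Sigma_0$ is an interval, so the result is an unbranched cover $F_0\to\Sigma_0$, with a map to $Y$.

Choose the gluing so that $F_0$ has as few components as possible. If there are several, then two of them contain arcs with the same label, because $w$ is connected. No arc separates its component, since its ends lie on different boundary circles. Cutting along the two arcs and regluing crosswise therefore merges the two components. So $F_0$ is connected. This is the hybriding trick of \cite{LM15}.

The $i$th boundary circle of $F_0$ wraps $k_i$ times around a circle of $Y$ given by a cycle of $T$. Let $D$ be a common multiple of the $k_i$. The surface $F_0$ has positive genus, because $\Sigma_0$ does. By Lemma~\ref{lem:neumann}, it has a connected cover $F_1$ of degree $2D$ in which the $i$th circle has $2k_i$ preimages, each of degree $D/k_i$. Every boundary circle of $F_1$ wraps exactly $D$ times around its image.

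For each pair $\{v,v'\}$ and each cycle of $T$, glue as many circles over $c_v$ as possible to circles over $c_{v'}$, matching labels. Call the result $F$. It is connected, has $\chi(F)<0$, and represents a positive multiple of the chain $w$. By \eqref{eq:boundary}, its remaining boundary circles cover the $C_j^+$ positively and the $C_j^-$ negatively. After the fixed homotopies, each of them covers some $\gamma_j$ with degree $kD$.

The cocycle of $Y$ pulls back to a cocycle on $F$ that satisfies the hypothesis of Lemma~\ref{lem:stable}, by Notation~\ref{not:sigma} and Lemma~\ref{lem:finite}(2). So $\pi_1F\to\Lambda$ is injective with quasiconvex image.
\end{proof}

\begin{theorem}\label{thm:real}
Theorem~\ref{thm:main} holds when $N$ is not complex hyperbolic.
\end{theorem}

\begin{proof}
Here $\kappa=0$, so Proposition~\ref{prop:balance} gives $[w]-\theta'\alpha=o(1)$. By Lemma~\ref{lem:bundle} and Corollary~\ref{cor:move}, we may assume that $[w]=\theta'\alpha$. This condition and \eqref{eq:boundary} are linear equations with rational coefficients in the values of $w$ on its support. They have a positive real solution, and hence a positive rational one. Now apply Proposition~\ref{prop:glue}.
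\end{proof}

\section{Complex hyperbolic manifolds}\label{sec:complex}

Now let $G=\mathrm{PU}(n,1)$ with $n\geq2$, and let $\omega_0$ be the K\"ahler form. Corollary~\ref{cor:move} cannot change the pairing with $\omega_0$. We therefore use two models on which $\omega_0$ has integrals of opposite signs, and adjust their proportions. The models are hybrids of real and complex Fuchsian groups, of the kind introduced by Goldman, Kapovich and Leeb \cite{GKL01}.

\begin{construction}[Two hybrid models]\label{cnst:hybrid}
Give $\Sigma$ a metric of curvature $-4$ on $Q$ and $-1$ outside $Q$. We require that the loops $c_v$ be geodesics of length $1$, and that the two circles of $\partial Q$ be very short geodesics on both sides.

Develop the complement of $Q$ into $\Pi$, with holonomy in $J$. Develop $Q$ holomorphically into a complex line, and lift its holonomy to $\mathrm{SU}(1,1)$, which acts on $\widetilde N$. We can arrange that both boundary circles have positive trace, and so act by transvections. Indeed, take the metric and a lift pulled back from a one-holed torus under a double cover. The two traces then agree, and a character $\pi_1Q\to\{\pm1\}$ changes both signs if necessary.

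Transvections of equal length are conjugate by any element of $G$ that matches their oriented axes. So the two developing maps can be glued along $\partial Q$, giving a flat $G$-bundle on $\Sigma$ and an equivariant map $\widetilde\Sigma\to\widetilde N$. Along each lift of $\partial Q$, a totally real half-plane meets a half-plane in a complex line, and these are necessarily orthogonal. The vertices lie outside $Q$, so we can frame them as before. We obtain a cocycle $a_0^+$ with $a_0^+(c_v)=h$ for positive $v$. The integral of $\omega_0$ over $\Sigma$ is the area of $Q$.

Complex conjugation fixes $\Pi$ pointwise, centralises $J$, and negates $\omega_0$. Applying it to $a_0^+$ gives a second cocycle $a_0^-$. The two models agree near the loops, and the integral of $\omega_0$ for the second is negative.
\end{construction}

\begin{lemma}\label{lem:stable2}
Lemma~\ref{lem:stable} remains true when each component of the finite cover of $\Sigma_0$ is modelled on either $a_0^+$ or $a_0^-$, in place of $a_0$.
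\end{lemma}

\begin{proof}
As before, $\widetilde F$ is convex in $\widetilde\Sigma$. Since the two models agree near the loops, they fit together into a map $\varphi\colon\widetilde F\to\widetilde N$ that is totally geodesic away from the lifts of $\partial Q$. It sends a geodesic to a piecewise geodesic whose angles are at least $\pi/2$, by orthogonality. Two segments meeting at such an angle form a $2$-quasigeodesic. By the collar lemma, the corners are as far apart as we like if $\partial Q$ was chosen short enough. So $\varphi$ is a quasi-isometric embedding by Theorem~\ref{thm:local}, with constants independent of $F$. The proof of Lemma~\ref{lem:stable} needs no more than this.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} in the complex hyperbolic case]
The subsurfaces $P_1$ and $P_2$ lie outside $Q$. So everything from Construction~\ref{cnst:bend} to Corollary~\ref{cor:move} applies to each of $a_0^\pm$, with $U$ taken from Lemma~\ref{lem:stable2}. We use the same $\Omega$ and $T$ for both. This gives complexes $Y^\pm$ that share their labelled loops, and classes $\kappa^\pm$.

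Define $\kappa_0\in H_2(N;\R)$ by $\bar\omega=\langle\omega,\kappa_0\rangle\omega_0$, so that $\langle\omega_0,\kappa_0\rangle=1$. By \eqref{eq:kappa}, we have $\kappa^\pm=\tau^\pm\kappa_0$, where $\tau^\pm$ is the $\nu$-average of $\sum_t\int_{\Delta_t(\xi)}\omega_0$. For the undeformed cocycle $a_0^\pm$, this sum is the integral of $\omega_0$ found in Construction~\ref{cnst:hybrid}, by Stokes' theorem. By continuity, $\tau^+>0>\tau^-$ if the bending and $\sigma$ are small.

Apply Proposition~\ref{prop:balance} to the first model as stated, and to the second with $\theta=0$, for which its proof is unchanged. We obtain nonnegative connected weights $w^\pm$ with
\[[w^+]-\theta'\alpha=\tau^+\kappa_0+o(1),\qquad [w^-]=\tau^-\kappa_0+o(1).\]
Choose $y$ so that $\beta=[w^+]+y[w^-]-\theta'\alpha$ pairs to zero with $\omega_0$. Then $y=-\tau^+/\tau^-+o(1)$ is positive, and $\beta=o(1)$. By Lemma~\ref{lem:bundle} and Corollary~\ref{cor:move}, we can change $w^+$ so that $\beta=0$. Replace $w^-$ by $yw^-$. The conditions
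\[\partial w^+=\theta\,b/|\Omega|,\qquad\partial w^-=0,\qquad[w^+]+[w^-]=\theta'\alpha\]
are rational linear equations, so we may take $w^\pm$ rational without changing their supports.

Run the proof of Proposition~\ref{prop:glue} for both weights, with a common denominator and a common $D$. This gives connected surfaces $F_1^\pm$, each with a partial pairing of its boundary circles. Fix a pair $\{v,v'\}$ and a cycle of $T$. Both weights are positive on all central triples, so each surface has a paired couple of circles over this cycle. Exchange the partners between these two couples, and then glue. The resulting surface $F$ is connected, has the required boundary, and represents a positive multiple of $[w^+]+[w^-]=\theta'\alpha$. It is $\pi_1$-injective and quasiconvex by Lemma~\ref{lem:stable2}.
\end{proof}

\end{document}
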